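# The arithmetic fundamental lemma for every $p$-adic field, by a local method

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove W. Zhang's arithmetic fundamental lemma for every unramified quadratic extension of $p$-adic fields, in every rank and for all regular semisimple elements. It was known for odd $p$ by global arguments; the case $p=2$ is new. Our proof is local and uniform in $p$. Its main ingredient is a closed formula for the intersection of a Kudla–Rapoport divisor with an arbitrary CM point, and for the Fourier transform of this intersection number.

## 1. Results

### 1.1. The main theorem

Let $p$ be any prime. Let $F/\mathbb Q_p$ be finite, with uniformizer $\pi$ and residue field $\mathbb F_q$, and let $E/F$ be the unramified quadratic extension. Let $\breve E$ be the completed maximal unramified extension, $k$ its residue field, and $C$ its completed algebraic closure, with $v(\pi)=1$.

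Let $V$ be the nonsplit Hermitian space of dimension $n$, that is, the one without a self-dual lattice. Let $\mathcal N=\mathcal N_n$ be the unitary Rapoport–Zink space of signature $(1,n-1)$, with its action of $U(V)$ and its Kudla–Rapoport divisors $Z(u)$ (see §2). Call $(g,u)\in U(V)\times V$ *regular* if $L(g,u)=\sum_{j=0}^{n-1}O_Eg^ju$ has rank $n$. For such a pair put
$$\operatorname{Int}(g,u)=\chi\big(\mathcal N\times\mathcal N,\ \mathcal O_{\Gamma_g}\otimes^{\mathbb L}\mathcal O_{Z(u)}\big),$$
where $\Gamma_g$ is the graph of $g$ and $Z(u)$ is embedded diagonally.

Let $S_n=\{\gamma\in GL_n(E):\gamma\bar\gamma=1\}$. A triple $y=(\gamma,u_1,u_2)\in S_n\times F^n\times (F^n)^*$ *matches* $(g,u)$ if $\gamma$ and $g$ have the same characteristic polynomial and $u_2\gamma^ju_1=(g^ju,u)$ for all $j\in\mathbb Z$. Put
$$\operatorname{Orb}(y,s)=\int_{GL_n(F)}\mathbf 1(h^{-1}\gamma h,h^{-1}u_1,u_2h)\,(-1)^{v(\det h)}|\det h|^s\,dh .$$
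Here $\mathbf 1$ is the indicator of the integral triples and $GL_n(O_F)$ has volume $1$. Put $\omega(y)=(-1)^{v\det(u_1,\gamma u_1,\dots,\gamma^{n-1}u_1)}$.

**Theorem A.** *For every $p$, including $p=2$, every $F$ and $n$, and every $y$ matching a regular pair $(g,u)$,*
$$\omega(y)\,\frac{d}{ds}\Big|_{s=0}\operatorname{Orb}(y,s)=-\operatorname{Int}(g,u)\log q .$$
*In particular the arithmetic fundamental lemma (AFL)*
$$\omega(\gamma)\,\partial\!\operatorname{Orb}(\gamma,\mathbf 1_{S_n(O_F)})=-\operatorname{Int}(g)\log q$$
*of [Z1] holds for all regular semisimple $g$, over every $p$-adic field.*

The second statement is the case where $(u,u)=1$ and $u_1,u_2$ are the last basis vector and covector. The integral then reduces to one over $GL_{n-1}(F)$, and $Z(u)=\mathcal N_{n-1}$. The cycles $\Delta$ and $(1\times g)\Delta$ defining $\operatorname{Int}(g)$ are the Tor-independent pullbacks of the diagonal and of $\Gamma_g$ to $Z(u)\times\mathcal N$.

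### 1.2. Previous results

W. Zhang formulated the AFL and proved it for $n\le3$ [Z1]. The minuscule case was proved by Rapoport–Terstiege–Zhang for $F=\mathbb Q_p$ and large $p$ [RTZ], and by He–Li–Zhu for all odd $p$ [HLZ]. For general $g$ it was proved by W. Zhang for $F=\mathbb Q_p$ and $p\ge n$ [Z2], by Mihatsch–Zhang for $q\ge n$ [MZ], and by Z. Zhang for every $F$ with $p$ odd [ZZ].

All these works assume $p\ne2$, and the last three use Shimura varieties. To my knowledge the case $p=2$ was open, and no local proof of the general case was known for any $p$.

### 1.3. The new ingredient

Fix a character $\psi$ of $F$ with conductor $O_F$. On any Hermitian space we use the self-dual measure and put
$$\hat f(u)=\int f(u')\,\psi(\operatorname{tr}_{E/F}(u',u))\,du'.$$

Suppose $g\in U(V)$ has distinct eigenvalues. The algebra $B=E[g]$ has a conjugate-linear involution with $\bar g=g^{-1}$. Write its fixed algebra as a product of fields $A=\prod A_i$. Let $e_i,f_i$ be the ramification and residue degrees of $A_i/F$, let $q_i=q^{f_i}$, and let $v_i$ and $|\cdot|_i$ be the normalized valuation and absolute value. Call $i$ *inert* if $B_i=A_i\otimes_FE$ is a field, that is, if $f_i$ is odd.

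Choose a linear form $\ell:A\to F$ making $O_A$ self-dual, and extend it $E$-linearly. Then $(u,u')=\ell\langle u,u'\rangle$ for a unique $B$-valued Hermitian form. Put $Q(u)=\langle u,u\rangle\in A$.

We have $V=\bigoplus V_i$. For inert $i$, let $V_i^\natural$ be the rank one Hermitian $B_i$-space not isomorphic to $V_i$. Put $V'=\bigoplus_{j\ne i}V_j$ and $V^{(i)}=V'\oplus V_i^\natural$.

For $x\in\mathcal N(O_C)$, let $\varphi_x(u)\in[0,\infty]$ be the valuation at $x$ of a local equation of $Z(u)$.

**Theorem B.** *The fixed points $x\in\mathcal N^g(O_C)$ correspond to triples $(i,\beta,T)$, where $i$ is inert, $\beta:B_i\to C$ is an $E$-embedding, and $T\subset V^{(i)}$ is a $g$-stable self-dual lattice. For $u=u'+u_i\in V'\oplus V_i$ put*
$$h_x(u)=\frac1{e_i(1-q_i^{-2})}\int_{V_i^\natural}\frac{\mathbf 1_T(u'+w)}{|Q(u_i)-Q(w)|_i}\,dw ,$$
*and let $r_x=\max\{h_x(u):(u,u)\notin O_F\}$. Then*
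$$\varphi_x=\max(0,h_x-r_x),\qquad \varphi_x+\hat\varphi_x=h_x .$$

This appears to be new for every $p$. It extends the formulas of Gross [Gr] and of Howard [Ho] to arbitrary orders in arbitrary rank. The kernel resembles the one in Q. Li's formula on Lubin–Tate towers [Li].

Several ideas are borrowed.

- The induction by an uncertainty principle is due to Beuzart-Plessis [BP] and W. Zhang [Z2].
- The Cayley map in §6 is from [ZZ], and the lattice formulation there is from [RTZ].
- For odd $p$, Proposition 3.1 is the local modularity of Li–Zhang [LZ], and Lemma 5.2 is due to Mihatsch [Mi]. We prove both for all $p$.
- The constructions of §§4.2–4.3 are modelled on Artin's use of formal Brauer groups of supersingular K3 surfaces [Ar].

## 2. Preliminaries

A *module* is a strict $\pi$-divisible formal $O_F$-module. A *Hermitian module* also has an $O_E$-action and a compatible principal polarization. Its Lie algebra is $\mathrm{Lie}_0\oplus\mathrm{Lie}_1$, where $O_E$ acts through the structure map and its conjugate respectively. The two ranks are its signature.

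Let $\mathcal E$ be the Hermitian module of signature $(0,1)$ over $O_{\breve E}$. The space $\mathcal N$ classifies Hermitian modules $X$ of signature $(1,n-1)$ with an $O_E$-linear polarized quasi-isogeny to $V\otimes_E\mathcal E$ modulo $\pi$. Each $u\in V$ is thus a quasi-homomorphism $\mathcal E\to X$, and $(u,u')=u'^*\circ u$. The closed locus where $u$ is a homomorphism is $Z(u)$.

We use the following standard foundations, together with (F3) in §4. None of them requires $p$ to be odd.

**(F1)** Over a ring in which $\pi$ is nilpotent, modules are equivalent to nilpotent $O_F$-displays. Grothendieck–Messing theory holds for the associated crystals ([ACZ], [KRZ, §3]).

**(F2)** Quasi-homomorphisms lift uniquely along nilpotent thickenings. The space $\mathcal N$ is a formal scheme, locally formally of finite type. Deformations of a point correspond to lifts of the rank one quotient $\mathrm{Lie}_0$ of the crystal. Hence $\mathcal N$ is formally smooth of relative dimension $n-1$, and the period map from its generic fibre to $\mathbb P(V)$ is étale and equivariant [RZ].

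**Lemma 2.1.**

1. *For $u\neq0$, $Z(u)$ is a Cartier divisor with normal bundle $\mathrm{Lie}_0$.*
2. *For a lattice $L$ of rank $n$, $Z(L)=\bigcap_{u\in L}Z(u)$ is a projective scheme over some $O_{\breve E}/\pi^m$.*
3. *Each quasi-compact closed subscheme of $\mathcal N$ is fixed by an open subgroup of $U(V)$.*

*Proof.* (1) Let $\mathcal I$ be the ideal of $Z(u)$. The obstruction to lifting $u$ takes values in $\operatorname{Hom}_{O_E}(\operatorname{Fil}\mathcal E,\operatorname{Lie}X)\cong\mathrm{Lie}_0$. It gives a surjection $\mathrm{Lie}_0^{-1}\to\mathcal I/\mathcal I^2$, so $\mathcal I$ is locally principal. A generator is nonzero, because the étale period map sends $Z(u)$ into a hyperplane.

(2) On $Z(L)$, a basis of $L$ gives an isogeny $\mathcal E^n\to X$ of fixed height. So $Z(L)$ is closed in the $\pi$-adic completion of a projective scheme of finite flat subgroups of $\mathcal E^n$. It has no $O_C$-point, since $L$ lies in no hyperplane. Hence $\pi$ is nilpotent on it.

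(3) On such a subscheme the framing and its inverse have bounded denominators. So elements close to $1$ induce automorphisms of $X$. ∎

We have $Z(u)\cap\mathcal N^g=Z(L(g,u))\cap\mathcal N^g$. Thus $\operatorname{Int}(g,u)$ is defined for regular pairs.

Let $R$ be a perfect $k$-algebra and let $W=W_{O_F}(R)$, with Frobenius $\sigma$. A point of $\mathcal N(R)$ has a covariant Dieudonné module $D=D_0\oplus D_1$ with operators $\mathbf F,\mathbf V$. That of $\mathcal E$ has a basis with $\mathbf F\varepsilon_1=\mathbf V\varepsilon_1=\varepsilon_0$. The map $u\mapsto u(\varepsilon_0)$ identifies $V\otimes_{O_E} W$ with $D_0[1/\pi]$, and $\tau=1\otimes\sigma^2$ with $\mathbf F\mathbf V^{-1}$.

Extend $(\,,)$ linearly in the first variable and $\sigma$-linearly in the second. Then $(y',y)=\sigma(y,\tau^{-1}y')$. Put $L^\vee=\{y:(y,L)\subset W\}$. Up to a unit, $(y,y')$ is the polarization pairing of $y$ with $\mathbf V^{-1}y'$. So $M=\mathbf VD_1$ and $M^+=D_0$ satisfy
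$$M^\vee=M^+,\qquad M+\tau M\subset M^+,\qquad M^+/M=\mathrm{Lie}_0 .$$
A vector $u\in V$ is a homomorphism if and only if $u\in M$.

**Lemma 2.2.** *Let $R$ be an algebraically closed field and $\Lambda=V\cap M$. Then $\pi\Lambda^\vee\subset\Lambda\subset\Lambda^\vee$, and the Hermitian $\mathbb F_{q^2}$-space $\mathbb V=\Lambda^\vee/\Lambda$ has odd dimension $2d+1$.*

*The images $U\subset U^+=U^\perp$ of $M\subset M^+$ in $\mathbb V\otimes R$ have dimensions $d$ and $d+1$, and the $\tau$-translates of $U^+$ span. If $d>0$, then $U^+=U+\tau U$, and $U+\dots+\tau^dU$ is a hyperplane containing no nonzero vector of $\mathbb V$.*

*Proof.* The largest $\tau$-stable lattice in $M$ is $\Lambda_W=\Lambda\otimes W$. By duality, $\Lambda^\vee_W$ is the smallest one containing $M^+$, and $M/\Lambda_W$ and $\Lambda_W^\vee/M^+$ have the same length $d$. If $M=\tau M$, then $d=0$ and we are done.

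Otherwise $M^+=M+\tau M$. Put $M_j=M+\dots+\tau^jM$. Since $\tau$ maps $M_j/M_{j-1}$ onto $M_{j+1}/M_j$, the chain grows by steps of length one until it reaches $M_{d+1}=\Lambda^\vee_W$. Hence $M_j\cap\tau M_j=\tau M_{j-1}$ for $1\le j\le d$.

It follows that every $\tau$-invariant subset of $M_d$ lies in $M$. Apply this to $\pi M_{d+1}$ and to $V\cap M_d$. ∎

For a point $x$ over $k$ or $O_C$, we write $\Lambda_x$ for the lattice of its reduction.

## 3. Vertical curves

**Proposition 3.1.** *Let $\Gamma\to\mathcal N$ be a morphism from a smooth projective connected curve over $k$. Then $\delta_\Gamma(u)=\deg\mathcal O(Z(u))|_\Gamma$ extends to an element of $C_c^\infty(V)$, and $\hat\delta_\Gamma=-\delta_\Gamma$.*

*Proof.* Take $\Lambda,\mathbb V,d$ at the geometric generic point. Then $\Gamma$ maps into $Z(\Lambda)$. So $\delta_\Gamma=\deg\mathrm{Lie}_0$ on $\Lambda$. Also $\delta_\Gamma=0$ outside $\Lambda^\vee$, because homomorphisms pair integrally. On $\Lambda^\vee\setminus\Lambda$ we have $\delta_\Gamma=\sum_{x\in\Gamma(k)}\varphi_x$, where $\varphi_x(u)$ is the order at $x$ of an equation of $Z(u)$.

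Over the perfection of $\Gamma$ we have $\Lambda_W\subset M\subset M^+\subset\Lambda^\vee_W\subset\pi^{-1}M$. The successive quotients have constant rank, so they are locally free. In particular $U\subset U^+$ are subbundles of $\mathbb V\otimes\mathcal O$. Let $K$ be the perfection of $k(\Gamma)$, and let $R\subset K$ be the valuation ring of $v_x$.

*Step 1: $\varphi_x(u)$ is the valuation of $u$ in the free module $(\mathbb V\otimes R)/U$.*

On $W[1/\pi]$ put $w(\sum\pi^j[a_j])=\inf_j q^jv_x(a_j)$. For $t>0$ and $\mathfrak a=\{v_x\ge t\}$, the kernel $W(\mathfrak a)$ of $W\to W_{O_F}(R/\mathfrak a)$ is $W\cap\{w\ge t\}$. For a free lattice $L$, let $w_L$ be the minimum of $w$ over the coordinates. Since $\tau M\subset M^+$ and $\pi M^+\subset M$,
$$w_{M^+}(\tau z)\ge q^2w_M(z)\ge q\,w_{M^+}(z).\tag{3.1}$$

By (F1), the homomorphism $\pi u$ is divisible by $\pi$ over $R/\mathfrak a$ exactly when some $y\in M$ satisfies
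$$\tau y\equiv y,\qquad \pi y\equiv\pi u\pmod{W(\mathfrak a)M^+}.$$
Here $y$ lifts the image of $\varepsilon_0$. For $z=u-y$ these conditions give $w_{M^+}(z)>0$ and $w_{M^+}(\tau z-z)\ge t$. By (3.1) they are therefore equivalent to $w_{M^+}(z)\ge t$.

Choose a basis $m_1,\dots,m_n$ of $M^+$ with $M=\langle\pi m_1,m_2,\dots,m_n\rangle$. Write
$$u\equiv[a_1]m_1+\sum_{j\ge2}\pi^{-1}[a_j]m_j\pmod M.$$
With $\alpha=v_x(a_1)$ and $\alpha'=\min_{j\ge2}v_x(a_j)$, we obtain $\varphi_x(u)=\min(\alpha,\alpha'/q)$.

The valuation of $u$ modulo $U$ is $\min(\alpha,\alpha')$. As $\tau u=u$, its valuation modulo $\tau U\subset U^+$ is $q^2$ times as large. So $\alpha'\ge q^2\min(\alpha,\alpha')$, and hence $\varphi_x(u)=\min(\alpha,\alpha')$.

Thus $\delta_\Gamma$ is a function on $\mathbb V$. If $d=0$ it vanishes, so assume $d>0$.

*Step 2: a formula for $\varphi_x$.*

Let $\theta$ be a linear form on $\mathbb V\otimes K$ with kernel $\tau^{-d}U+\dots+U$. It embeds $\mathbb V$ in $K$. Let $\theta_j$ be the linear form equal to $\theta^{q^{2j}}$ on $\mathbb V$. The forms $\theta_0,\dots,\theta_{2d}$ are independent by Moore's determinant. Therefore
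$$U=\bigcap_{j=0}^d\ker\theta_j,\qquad U^+=\bigcap_{j=1}^d\ker\theta_j .\tag{3.2}$$
Put $\nu_x(u)=v_x(\theta(u))$ for $u\ne0$, and $\nu_x(0)=0$. Let $\mu_x$ be the largest $t$ such that $\{u:v_x\theta(u)\ge t\}$ has dimension greater than $d$. We claim that
$$\varphi_x(u)=\max(0,\nu_x(u)-\mu_x)\quad(u\ne0),\qquad \deg\mathrm{Lie}_0=-\sum_x\mu_x.\tag{3.3}$$

View $\mathbb V$ inside $K$, and let $\mathbb V_+=\mathbb V\cap\{v_x>\mu_x\}$. By (3.2), the dual of $(\mathbb V\otimes R)/U$ consists of the polynomials $P=\sum_{j=0}^dc_jZ^{q^{2j}}$ with $P(\mathbb V)\subset R$. Restriction to $U^+/U$ sends $P$ to $c_0\theta$.

Take such a $P\neq0$ and work over an algebraically closed valued extension. The preimage of the unit disc is $\ker P+\mathbb D$, where $\mathbb D$ is the largest disc about $0$ mapped into the unit disc. Since $|\mathbb V/\mathbb V_+|>q^{2d}\ge|\ker P|$, the disc $\mathbb D$ contains $\{v_x\ge\mu_x\}$. Hence
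$$v_x(c_0)\ge-\mu_x,\qquad v_xP(u)\ge\max(0,\nu_x(u)-\mu_x).$$

To attain these bounds, choose a $(d+1)$-dimensional space $\mathbb V_1$ between $\mathbb V_+$ and $\mathbb V\cap\{v_x\ge\mu_x\}$, and a complement $\mathbb V_2$. If $u\notin\mathbb V_+$, choose $\mathbb V_2$ so that $u\notin\mathbb V_2+\mathbb V_+$. Put
$$P=cZ\prod_{0\ne a\in\mathbb V_2}(1-Z/a),\qquad v_x(c)=-\mu_x .$$
Then $P(\mathbb V)=P(\mathbb V_1)\subset R$, and both bounds are attained. This proves (3.3).

Setting $\varphi_x(0)=-\mu_x$, we now have $\delta_\Gamma=\sum_x\varphi_x$ on all of $\mathbb V$.

*Step 3: duality.*

For a subspace $\mathbb V'$, let $\operatorname{Mo}(\mathbb V')$ be the Moore determinant of a basis. Moore's product formula gives $\sum_{a\in\mathbb V'}\nu_x(a)=(q^2-1)v_x\operatorname{Mo}(\mathbb V')$. Summing the character over lines, we find for $u\neq0$
$$q^{2d+1}\hat\nu_x(u)=q^2\,v_x\operatorname{Mo}(u^\perp)-v_x\operatorname{Mo}(\mathbb V).$$

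Write $\theta_j=(\cdot\,,z_j)$, so that $z_{j+1}=\tau z_j$. By (3.2) and $U^+=U^\perp$, the vectors $z_1,\dots,z_d$ span $U$. Consequently $z_d$ spans the common kernel of $\theta_0,\dots,\theta_{2d-1}$. Up to $\mathbb F_{q^2}^\times$ and a factor independent of $u$, we get
$$\operatorname{Mo}(u^\perp)=(z_d,u)=\theta_{d-1}(u)^q=\theta(u)^{q^{2d-1}}.$$
So $\hat\nu_x-\nu_x$ is constant on $\mathbb V\setminus0$.

Let $\nu^+,\nu^-$ be the maximum and minimum of $\nu_x$ on $\mathbb V\setminus 0$. Then
$$\nu_x+\nu^+\mathbf 1_{0}-\nu^-=\sum_j b_j\mathbf 1_{\mathbb F_j},\qquad b_j>0,$$
for a chain of nonzero proper subspaces $\mathbb F_j$. The Fourier transform has the same shape, with chain $\mathbb F_j^\perp$. Such a sum is determined by its restriction to $\mathbb V\setminus0$ modulo constants. So the Fourier transform permutes the terms, exchanging those of dimension $\le d$ with those of dimension $>d$.

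By (3.3), the terms of dimension $\le d$ add up to $\varphi_x+\nu^+\mathbf 1_0$. Therefore $\varphi_x+\hat\varphi_x-\nu_x$ is constant on all of $\mathbb V$. Since $\sum_x\nu_x=0$, the function $\delta_\Gamma+\hat\delta_\Gamma$ is constant on $\mathbb V$. It is also its own Fourier transform, so it is zero. ∎

## 4. CM points: proof of Theorem B

For a finite étale $F$-algebra $K$, let $\mathcal X_K=\mathcal X_F\otimes_FK$ be the Fargues–Fontaine curve of $C^\flat$. Its points above $\infty$ are the $\infty_\beta$, for $\beta:K\to C$. We use the following facts.

**(F3)** A module $X$ over $O_C$ has a vector bundle on $\mathcal X_F$, depending only on $X\bmod\pi$ up to isogeny. Its sections form the universal cover $\tilde X(O_C)=\varprojlim_\pi X(O_C)$, and its fibre at $\infty$ is the de Rham module. The logarithm is evaluation at $\infty$ followed by projection to the Lie algebra. Its kernel is $T(X)[1/\pi]$. This description is functorial on perfectoid $C$-algebras.

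Conversely, a quotient of the fibre of dimension $\dim X$ comes from a lift up to isogeny if and only if the corresponding kernel is finite-dimensional. The lifts then correspond to the lattices in that kernel ([SW1, §§4–6], [FF]).

Duality of bundles induces the perfect pairing of $T(X)$ with $T(X^\vee)$, valued in the Lubin–Tate module of $F$ ([Fal], [Far]). One can also see this from the Breuil–Kisin–Fargues module, which yields both the display and the Tate module compatibly with duals ([SW2, Theorem 14.4.1], [La]).

### 4.1. Periods, and a one-dimensional group

Let $\infty_0,\infty_1\in\mathcal X_E$ correspond to the structure embedding and its conjugate. Fix an $O_E$-generator $\mathbf t$ of $T(\mathcal E)$. It identifies the bundle of $\mathcal E$ with $\mathcal O(\infty_1)$. So for $x\in\mathcal N(O_C)$,
$$\tilde X(O_C)=H^0(\mathcal X_E,V\otimes\mathcal O(\infty_1)).$$
The constant section $u\in V$ is $u(\mathbf t)$.

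Extend $(\,,)$ sesquilinearly to rational sections, using the involution of $\mathcal X_E/\mathcal X_F$. This is the polarization form divided by its value on $\mathbf t$. By (F3), the points of $\mathcal N(O_C)$ with a given period correspond to the self-dual lattices in the kernel of the logarithm.

A $g$-fixed period is the eigenline of an $E$-homomorphism $\beta:B\to B_i\to C$. The Hodge filtration at $\infty_1$ is then the $\bar\beta$-eigenline. The kernel of the $\mathrm{Lie}_1$-component of the logarithm, and the kernel of the whole logarithm, are respectively
$$V\otimes_BH^0(\mathcal X_B,\mathcal O(\infty_{\bar\beta}))\quad\text{and}\quad V\otimes_BH^0(\mathcal X_B,\mathcal O(\infty_{\bar\beta}-\infty_\beta)).\tag{4.1}$$
If $i$ is not inert, the two points lie on different components, and the second space is infinite-dimensional. So assume $i$ is inert.

Let $\varpi$ be a uniformizer of $A_i$, and let $\mathcal G$ be the Lubin–Tate group of $(B_i,\varpi)$ over $O_C$, via $\beta$. On its universal cover put $\tilde v(z_0,z_1,\dots)=\lim_j q_i^{2j}v(z_j)$.

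Write $\mathcal X_{B_i}=\mathcal Y/\sigma_i^2$, where the $q_i$-Frobenius $\sigma_i$ induces the involution over $\mathcal X_{A_i}$. By [FS, II.2.2], the map
$$z\mapsto\sum_{j\in\mathbb Z}\varpi^j[z^{q_i^{-2j}}]$$
identifies $\tilde{\mathcal G}(O_C)=\mathfrak m_{C^\flat}$ with the functions on $\mathcal Y$ satisfying $\sigma_i^2=\varpi$. Thus $\sigma_i$ acts on $\tilde{\mathcal G}(O_C)$ and multiplies $\tilde v$ by $q_i$. A generator $t$ of $T(\mathcal G)$ has divisor $\infty_\beta$, and $\sigma_it$ has divisor $\infty_{\bar\beta}$. Moreover
$$\tilde v(t)=\frac1{e_i(1-q_i^{-2})}.$$

Choose $0\ne u_0\in V_i$ and put $w_0=u_0\,t/\sigma_it$. The second space in (4.1) is $V'\oplus B_iw_0$, and
$$Q(w_0)=Q(u_0)\,t/\sigma_i^2t=Q(u_0)/\varpi .$$
So $B_iw_0\cong V_i^\natural$. This proves the classification in Theorem B.

Fix $x=(i,\beta,T)$. Let $H$ be the kernel of the $\mathrm{Lie}_1$-component of the logarithm on the rigid generic fibre of $X$. It is a smooth rigid group of dimension one.

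**Lemma 4.1.** *The identity component $H^0$ is the generic fibre of a one-dimensional formal group $G$ over $O_C$. Define $\operatorname{val}$ on $H(C)$ as the valuation of a coordinate of $G$ on $H^0$, and as $0$ elsewhere. Then the image of $u\in V$ in $H(C)$ has $\operatorname{val}$ equal to $h_x(u)$.*

*Proof.* Multiplication by $\sigma_it/u_0$ on the $i$-th factor identifies the first space in (4.1) with $V'\times\tilde{\mathcal G}$. This is functorial on perfectoid $C$-algebras. Hence $H=(V'\times\tilde{\mathcal G})/T$ and $H^0=\tilde{\mathcal G}/T_i$ as diamonds, where $T_i=T\cap V_i^\natural$.

The latter quotient is the generic fibre of the group $G$ isogenous to $\mathcal G$ with Tate module $T_i$. The isomorphism is analytic, because smooth rigid spaces embed fully faithfully into diamonds [SW2, Proposition 10.2.3].

The identification sends $w_0$ to $t$ and $u_0$ to $\sigma_it$. So $\tilde v(y)=\tilde v(t)|Q(w_0)|_i/|Q(y)|_i$ for $y$ in either $V_i$ or $V_i^\natural$. The valuations of $Q$ on these two spaces have opposite parity. Therefore
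$$\tilde v(u_i-w)=\tilde v(t)\,\frac{|Q(w_0)|_i}{|Q(u_i)-Q(w)|_i}.$$

Under an isogeny of one-dimensional formal groups, the valuation of a point is the sum of the valuations of its preimages. Apply this to $\tilde{\mathcal G}/\varpi^jT(\mathcal G)\to G$ and let $j\to\infty$. We get
$$\operatorname{val}(y)=\operatorname{vol}(O_{B_i}w_0)^{-1}\int_{T_i}\tilde v(y-w)\,dw,\qquad \operatorname{vol}(O_{B_i}w_0)=|Q(w_0)|_i .$$
Finally, $u$ maps into $H^0$ if and only if $u'+w\in T$ for some $w\in V_i^\natural$. In that case $u\equiv u_i-w$ modulo $T$. The formula follows. ∎

### 4.2. Extensions of $\mathcal E$ by $X$

The period map is étale, so $x$ is defined over $O_K$ for a finite extension $K/\breve E$. For an $O_K$-algebra $R$ in which $\pi$ is nilpotent, let $\mathbb G(R)$ be the set of classes of pairs $(Y,\varsigma)$. Here
$$0\to X\to Y\to\mathcal E\to0$$
is an extension of modules with $O_E$-action, and $\varsigma:\mathcal E\to Y$ is an $O_E$-linear quasi-homomorphism splitting it.

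This is a group under Baer sum. A class is zero exactly when $\varsigma$ is a homomorphism. Extend $\mathbb G$ to adic rings by taking limits. For $u\in V$ put $b(u)=(X\times\mathcal E,(u,1))$.

Along a square-zero ideal $\mathfrak a$, lifts of $(Y,\varsigma)$ correspond to $O_E$-stable lifts of the Hodge filtration compatible with those of $X$ and $\mathcal E$. These exist and form a torsor under $\mathrm{Lie}_0\otimes\mathfrak a$. So $\mathbb G$ is formally smooth.

The deformations of $0\in\mathbb G(k)$ form a closed subfunctor of the deformation space of $X_k\times\mathcal E_k$. They therefore form a one-dimensional formal group $\mathfrak B=\operatorname{Spf}O_K[[z]]$. On it, the closed locus where $\varsigma$ is a homomorphism is $z=0$. In particular
$$\varphi_x(u)=v(z(b(u)))\qquad(u\in\Lambda_x).\tag{4.2}$$

Over a $\pi$-adic $O_C$-algebra $R$, the image in $Y(R)$ of $\varsigma(\mathbf t)\in\tilde Y(R)$ lies in $X(R)$. This defines a homomorphism $\operatorname{ev}:\mathbb G(R)\to X(R)$. It sends $b(u)$ to the image of $u$.

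**Lemma 4.2.** *On $O_C$-points, $\operatorname{ev}$ is injective with image in $H(C)$. There is $r\ge0$ such that $\operatorname{ev}(\mathfrak B(O_C))=\{\operatorname{val}>r\}$ and $\varphi_x=\max(0,h_x-r)$.*

*Proof.* The value $\mathbf t(\infty)$ spans $\operatorname{Fil}\mathcal E$, which is the $0$-component of the de Rham module. The logarithm of $\operatorname{ev}(Y,\varsigma)$ is the image of $\varsigma(\mathbf t(\infty))$. So it lies in $\mathrm{Lie}_0$.

Suppose $\operatorname{ev}(Y,\varsigma)=0$. Then $\varsigma$ respects the Hodge filtrations, so some $\pi^m\varsigma$ is a homomorphism over $O_C$. Also $\varsigma(\mathbf t)\in T(Y)$. Thus $\pi^m\varsigma$ kills $\mathcal E[\pi^m]$, and $\varsigma$ is a homomorphism. This proves injectivity.

On the generic fibre of $\mathfrak B$, the map $\operatorname{ev}$ is an analytic homomorphism to $H^0$. It is given by a power series $cz+\cdots$ whose only zero in the open disc is $0$. We have $c\ne0$, since the characteristic is zero. Such a series adds $r=v(c)$ to valuations and maps onto $\{\operatorname{val}>r\}$.

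By (4.2), $\varphi_x=h_x-r$ on $\Lambda_x$. Conversely, if $h_x(u)>r$, injectivity shows that $b(u)\in\mathfrak B(O_C)$, so $u\in\Lambda_x$. ∎

### 4.3. The radius

**Lemma 4.3.** *We have $h_x\ge r$ on $\Lambda_x^\vee$.*

*Proof.* Use Lemma 2.2 at the reduction of $x$, and let
$$S=\{y\in\mathbb V\otimes k:\ \tau y-y\in U^+\}.$$
This is a smooth affine group, finite étale over $U^+$ with kernel $\mathbb V$.

We claim that $S$ is connected. Otherwise some nonzero $\mathbb F_{q^2}$-linear form $l$ on $\mathbb V$ kills $\mathbb V\cap S^0$. Then $l|_{S^0}$ descends to a polynomial $P$ on $U^+$ with $P^{q^2}-P=l|_{U^+}$. The right side is a nonzero linear form, because the $\tau$-translates of $U^+$ span. This is impossible for degree reasons.

Over the perfection of $S$, lift the tautological point to $\tilde y\in\Lambda_x^\vee\otimes W$, and put $\varepsilon=\varepsilon_0+\tilde y$. Since $\tau\varepsilon-\varepsilon\in M^+=D_0$, the lattice
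$$D(X_k)_W\oplus W\varepsilon\oplus W\mathbf V^{-1}\varepsilon$$
in the isocrystal of $X_k\times\mathcal E_k$ is stable under $\mathbf F$ and $\mathbf V$. It defines a point of $\mathbb G$. For $u\in\Lambda_x^\vee$, its fibre at $\bar u\in\mathbb V$ is $b(-u)$.

The module so obtained is the quotient of $X_k\times\mathcal E_k$ by a finite locally free subgroup. So the point descends to a finite Frobenius cover $S'$ of $S$, which is again smooth, affine and irreducible. Lift $S'$ to a smooth affine formal $O_K$-scheme, and lift the point using the formal smoothness of $\mathbb G$.

Now $\operatorname{ev}$ maps the generic fibre over $C$, a connected affinoid, to $H$. It maps the residue polydisc of $0$ into $\operatorname{ev}(\mathfrak B(O_C))$. So the whole image lies in $H^0$, and the coordinate of $G$ pulls back to a function of valuation $>r$ on that polydisc.

The supremum norm of a function on this affinoid equals its supremum on any residue polydisc. Indeed, a nonzero function on $S'$ is nonzero in each completed local ring. Hence $\operatorname{val}\ge r$ on the whole image.

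At an $O_K$-point lifting $\bar u$, our family differs from $b(-u)$ by an element of $\mathfrak B(O_K)$. Therefore $h_x(u)\ge r$. ∎

### 4.4. The Fourier transform

Let $U_j\subset V_i$ and $U_j^\natural\subset V_i^\natural$ be the lattices where $v_iQ\ge j$. Their duals are $U_{-1-j}$ and $U^\natural_{-1-j}$. The product of their volumes is $q_i^{-2j-1}$. Up to a constant, $h_x$ equals $\sum_{j\in\mathbb Z}q_i^jh_j$, where
$$h_j(u)=\mathbf 1_{U_j}(u_i)\int_{U_j^\natural}\mathbf 1_T(u'+w)\,dw .$$
The series converges in $L^1_{\rm loc}$. Since $\hat{\mathbf 1}_T=\mathbf 1_T$, Plancherel's formula gives $\hat h_j=q_i^{-2j-1}h_{-1-j}$. Hence $\hat h_x=h_x$ as a distribution.

Write $h_x=\varphi_x+\min(h_x,r)$. By Lemma 4.3 and the ultrametric inequality, the second term is invariant under translation by $\Lambda_x^\vee$. Its Fourier transform is therefore supported on $\Lambda_x$. So $\hat\varphi_x=h_x$ outside $\Lambda_x$.

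Since $\varphi_x$ is supported on $\Lambda_x$, the function $\hat\varphi_x$ is constant on $\Lambda_x^\vee$. On the nonempty set $\Lambda_x^\vee\setminus\Lambda_x$ we have $h_x=r$, so this constant is $r$. It follows that $\varphi_x+\hat\varphi_x=h_x$ everywhere.

Finally, $\Lambda_x^\vee$ contains vectors of nonintegral norm and $\Lambda_x$ does not. So $r=r_x$. This proves Theorem B. ∎

## 5. The fixed point cycle

Let $\mathcal Z$ be $\mathcal N$ or $Z(u)$, mapped to $\mathcal N\times\mathcal N$ by $(1,g)$. Let $\mathcal I$ be the ideal of $S=\mathcal Z\cap\mathcal N^g$ in $\mathcal Z$. Let $\Omega$ be the restriction to $S$ of the conormal bundle of the diagonal. It has rank $n-1$ and surjects onto $\mathcal I/\mathcal I^2$.

The derived pullback of the diagonal to $\mathcal Z$ is locally a Koszul complex. Its $\mathcal I$-adic filtration gives a canonical spectral sequence, convergent by Artin–Rees [Se, Chapters IV–V]. Its class in the Grothendieck group of $S$ is therefore
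$$\sum_j(-1)^j\operatorname{Tor}_j^{\operatorname{Sym}\Omega}\big(\operatorname{gr}_{\mathcal I}\mathcal O_{\mathcal Z},\mathcal O_S\big).\tag{5.1}$$

For $g$ with distinct eigenvalues, let $\mathbb T=\{a\in B:a\bar a=1\}$ be its centralizer.

**Proposition 5.1.** *Suppose $g$ has distinct eigenvalues. There are a discrete cocompact subgroup $\Pi\subset\mathbb T$, acting freely on $\mathcal N^g(O_C)$ with finitely many orbits, and $\delta\in C_c^\infty(V)$ with $\hat\delta=-\delta$, such that for all regular $(g,u)$*
$$\operatorname{Int}(g,u)=\sum_{x\in\mathcal N^g(O_C)}\varphi_x(u)+\sum_{a\in\Pi}\delta(au).$$
*This function is locally constant in $u$ on the regular locus.*

*Proof.* First we show that $\pi$ generates an ideal of definition of $\mathcal N^g$. If it did not, some completed local ring would give a map $\operatorname{Spf}k[[t]]\to\mathcal N^g$ not factoring through $\mathcal N_{\rm red}$.

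The resulting $p$-divisible group over $k[[t]]$ has an action of an order in $B$, and $\dim_{\mathbb Q_p}B$ is its height. The isogeny factor belonging to each field factor of $B$ is then isoclinic on both fibres. So the Newton polygon is constant, and the group is isoclinic. It is therefore isogenous to a constant group [OZ, §3]. By rigidity the framing is defined over $\operatorname{Spec}k[[t]]$, so the map does factor through $\mathcal N_{\rm red}$. This is a contradiction.

The generic fibre of $\mathcal N^g$ is étale over $\breve E$, since the period map is étale and $g$ has reduced isolated fixed points on $\mathbb P(V)$. Let $S^h\subset\mathcal N^g$ be defined by the $\pi$-power torsion. It is locally finite flat over $O_{\breve E}$.

Choose a torsion-free discrete cocompact $\Pi\subset\mathbb T$. The $g$-stable lattices form finitely many $B^\times$-orbits. Those with $\pi\Lambda^\vee\subset\Lambda\subset\Lambda^\vee$ form finitely many $\Pi$-orbits, because this condition on $a\Lambda$ bounds the valuations of $a\bar a$.

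By Lemma 2.1(2), the $\Pi$-translates of one quasi-compact open set cover $\mathcal N^g$. Only finitely many $\Lambda_x$ occur on that set, and they have compact stabilizers. After shrinking $\Pi$, the map $\mathcal N^g\to\mathcal N^g/\Pi$ is thus a Zariski-locally trivial covering of a noetherian formal scheme. We compute (5.1) for $\mathcal Z=\mathcal N$ on this quotient.

Since the generic fibre is étale, $\operatorname{gr}_{\mathcal I}\mathcal O_{\mathcal N}$ modulo $\pi$-power torsion is $\operatorname{Sym}\Omega|_{S^h}$. It contributes $[\mathcal O_{S^h}]$.

The torsion has a finite filtration whose quotients are coherent sheaves on a vector bundle of rank $n-1$ over $(\mathcal N^g/\Pi)_{\rm red}$. Their supports have dimension at most $\dim\mathcal N=n$. Pullback to a vector bundle is surjective on Chow groups [Fu, Proposition 1.9], hence on the graded pieces of the dimension filtration of the Grothendieck group [Fu, Example 15.1.5]. So the torsion contributes a finite combination of classes of curves and points.

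Now intersect with $Z(u)$. The class $[\mathcal O_{S^h}]$ gives $\sum_x\varphi_x(u)$, and points give $0$. The normalization $\Gamma$ of each curve lifts to a finite map into $\mathcal N^g$. Its image lies in some $Z(\Lambda)$, so $\Gamma$ is projective. It contributes $\sum_{a\in\Pi}\delta_\Gamma(au)$. The formula follows from Proposition 3.1.

Near a regular $u$, the lattice $L(g,u)$ is constant and only finitely many terms are nonzero. Each term is locally constant there. ∎

**Lemma 5.2.** *For fixed $u$, $\operatorname{Int}(g,u)$ is locally constant in $g$ on the whole regular locus.*

*Proof.* Near a given $g$, the lattice $L=L(g,u)$ is constant. By Lemma 2.1, so is the restriction of $g$ to the first infinitesimal neighbourhood of $Z(L)$. That restriction determines $S=Z(u)\cap\mathcal N^g$ and the map $\Omega\to\mathcal I/\mathcal I^2$. Apply (5.1) with $\mathcal Z=Z(u)$. ∎

## 6. Lattice counts and reduction of the rank

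In this section $V$ may be split or nonsplit. For a regular pair $(g,u)$, let $\kappa$ be the conjugate-linear involution of $V$ with $\kappa(g^ju)=g^{-j}u$. It satisfies $(\kappa y,\kappa y')=\overline{(y,y')}$. Put
$$J_s(g,u)=\sum_\Lambda(-q^s)^{\operatorname{length}\Lambda/L(g,u)},\qquad \partial J=-\frac1{\log q}\,\frac{dJ_s}{ds}\Big|_{s=0}.$$
The sum is over the $O_E$-lattices with
$$g\Lambda=\kappa\Lambda=\Lambda,\qquad u\in\Lambda,\qquad(\Lambda,u)\subset O_E .$$
Let $\Theta(g,u)$ be the number of $g$-stable self-dual lattices containing $u$. All these lattices lie between $L(g,u)$ and its dual. So $J_s$ and $\Theta$ are locally constant.

Suppose $y$ matches $(g,u)$. The isomorphism $\gamma^ju_1\mapsto g^ju$ carries conjugation to $\kappa$, and $u_2$ to $(\cdot\,,u)$. Taking $\Lambda=hO_E^n$ gives
$$\omega(y)\operatorname{Orb}(y,s)=q^{-ms}J_s(g,u),\qquad m=v\det(u_1,\dots,\gamma^{n-1}u_1).$$
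Since $\Theta=0$ on nonsplit spaces, Theorem A follows from the next statement. Its first half is the known Jacquet–Rallis fundamental lemma, which we reprove along the way.

**Theorem 6.1.** *For every regular pair, $J_0=\Theta$. If $V$ is nonsplit, then also $\partial J=\operatorname{Int}$.*

**Lemma 6.2.** *If Theorem 6.1 holds in dimension $n-1$, then it holds in dimension $n$ whenever $(u,u)\notin\pi O_F$.*

*Proof.* All the quantities vanish unless $(u,u)$ and $(gu,u)$ are integral. They are unchanged when $u$ is scaled by a unit, or $g$ by an element of norm one. There are $q+1\ge3$ residue classes of norm one. So we may assume that $(u,u)=1$ and that $1-d$ is a unit, where $d=(gu,u)$.

Put $V^\flat=u^\perp$, and write $gu=b+du$ and $g^{-1}u=b'+\bar du$. Define $g^\flat\in U(V^\flat)$ by
$$g(y+tu)=g^\flat y+tu,\qquad t=\frac{(y,b')}{1-d}.\tag{6.1}$$
This $t$ is the unique scalar for which $g$ preserves the $u$-coordinate. Applying (6.1) to $g^{-1}u+\zeta u$, with $\zeta=(1-\bar d)/(1-d)$, gives $g^\flat b'=\zeta b$. Also
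$$u\wedge gu\wedge\dots\wedge g^{n-1}u=u\wedge b\wedge g^\flat b\wedge\dots\wedge(g^\flat)^{n-2}b.\tag{6.2}$$
So $(g^\flat,b)$ is regular. We show that it has the same $J_s$, $\Theta$ and $\operatorname{Int}$ as $(g,u)$.

The conditions $u\in\Lambda$ and $(\Lambda,u)\subset O_E$ mean that $\Lambda=\Lambda^\flat\oplus O_Eu$. Such a lattice is $g$-stable if and only if
$$g^\flat\Lambda^\flat=\Lambda^\flat,\qquad b\in\Lambda^\flat,\qquad(\Lambda^\flat,b')\subset O_E.$$
Given the first condition, we may replace $b'$ by $b$ in the last.

By (6.1), conjugation by $\kappa$ inverts $g^\flat$. As $\kappa b=b'$, the involution attached to $(g^\flat,b)$ is $\zeta^{-1}g^\flat\kappa$. It preserves the same $g^\flat$-stable lattices as $\kappa$. Together with (6.2), this settles $J_s$ and $\Theta$.

Now let $V$ be nonsplit. The idempotent $uu^*$ identifies $Z(u)$ with $\mathcal N^\flat=\mathcal N_{n-1}$. The intersection of $\Gamma_g$ with $\mathcal N^\flat\times\mathcal N^\flat$ is $Z(u)\cap Z(g^{-1}u)$. This is the Cartier divisor $Z(b')$ of $\mathcal N^\flat$, so the intersection is Tor-independent.

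For all $y\in V^\flat$ and $t\in E$ we have
$$(g^\flat\oplus1)^{-1}g\,(y+tu)=y+tu+\Big(t-\frac{(y,b')}{1-d}\Big)\big(\zeta^{-1}b'+(d-1)u\big).$$
Where $u$ and $b'$ are homomorphisms, this unitary map is an endomorphism of $X$, hence an automorphism. So the intersection is the graph of $g^\flat$ over $Z(b')$. Intersecting with the diagonal of $\mathcal N^\flat$ gives
$$\operatorname{Int}(g,u)=\operatorname{Int}(g^\flat,b')=\operatorname{Int}(g^\flat,g^\flat b')=\operatorname{Int}(g^\flat,b).\qquad∎$$

## 7. Fourier analysis and the end of the proof

Fix the characteristic polynomial of $g$, and assume it is separable. We may assume it is integral, since otherwise all the quantities vanish. Use $A,B,\ell,Q,\mathbb T$ as before.

A regular pair with this polynomial is determined up to isomorphism by $\xi=Q(u)\in A^\times$. It is the pair $(g,1)$ in the space $B$ with form $\ell(\xi a\bar a')$. In particular $(u,u)=\ell(\xi)$. Put
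$$\eta(\xi)=(-1)^{\sum f_iv_i(\xi)},\qquad A^\pm=\{\eta=\pm1\},\qquad|\xi|=\prod_i|\xi_i|_i .$$
The space is split exactly when $\xi\in A^+$. We regard $J_s,\partial J,\Theta$ and $I=\operatorname{Int}$ as locally constant functions on $A^\times$, with $I=0$ on $A^+$.

Give $O_A$ volume $1$, and put $\tilde\Phi(b)=\int\Phi(\xi)\psi(\ell(b\xi))\,d\xi$. Define a unitary involution $\mathcal H$ of $L^2(A)$ by
$$\widetilde{\mathcal H\Phi}(b)=\eta(b)\,|b|^{-1}\,\tilde\Phi(-1/b).$$

**Lemma 7.1.** *If $\Phi\in L^2(A)$ is supported on $\{\ell(\xi)\in\pi O_F\}$ and $\mathcal H\Phi=\Phi$, then $\Phi=0$.*

*Proof.* The finite measure $|\tilde\Phi|^2db$ is invariant under $b\mapsto-1/b$ and under translation by $\pi^{-1}O_F$. The corresponding matrices generate $SL_2(F)$. So the measure is invariant under all translations by $F$, and must vanish. ∎

### 7.1. The geometric side

Call a function on $A^\times$ *tame* if it has bounded support and is bounded by a polynomial in the $|v_i(\xi)|$. Tame functions lie in $L^1\cap L^2$.

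Let $V$ be any Hermitian $B$-space of rank one. Put $A_V=Q(V)\cap A^\times$, and let $\eta_V$ be the value of $\eta$ on it. The sets $A_V$ partition $A^\times$. For a function $f$ on $V$, define a function supported on $A_V$ by
$$\operatorname{Av}f(Q(u))=\int_{\mathbb T}f(au)\,da .$$
Normalize $da$ so that $\int_A\operatorname{Av}f=\int_Vf$.

For $f\in C_c^\infty(V)$, the function $\operatorname{Av}f$ is tame, and
$$\operatorname{Av}\hat f=\eta_V\,\mathcal H\operatorname{Av}f.\tag{7.1}$$
Indeed $\widetilde{\operatorname{Av}f}(b)=\int_Vf\cdot\psi(\ell(bQ))$, and the Fourier transform of $\psi(\ell(bQ))$ is
$$\eta_V\,\eta(b)\,|b|^{-1}\,\psi(-\ell(Q/b)).$$
This follows by completing the square. The remaining Gauss integral $\int_{B_i}\psi(\ell(cz\bar z))\,dz$ equals $(-q_i)^{v_i(c)}$ for inert $i$, and $q_i^{v_i(c)}$ otherwise. This holds for $p=2$ as well, because the norm is surjective on units.

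The functions $\operatorname{Av}f$ are dense in $L^2(A_V)$. So $\mathcal H$ preserves each $L^2(A_V)$. On a split $V$, the function $\Theta$ is a finite linear combination of the $\operatorname{Av}\mathbf 1_T$ with $T$ self-dual. Hence $\Theta$ is tame and
$$\mathcal H\Theta=\Theta.\tag{7.2}$$

For $\xi\in A^-$ put
$$\mathcal K(\xi)=\sum_i\frac{f_i}{1-q_i^{-1}}\int_{A_i}\frac{\Theta(\xi^{i},\zeta)}{|\xi_i-\zeta|_i}\,d\zeta ,$$
where $(\xi^i,\zeta)$ is $\xi$ with its $i$-th coordinate replaced by $\zeta$. Only inert $i$ contribute, since $\Theta$ vanishes on $A^-$.

**Proposition 7.2.** *The function $I$ is tame, and $I-\mathcal HI=\mathcal K$ almost everywhere on $A^-$.*

*Proof.* Work on one $A_V$ with $V$ nonsplit. By Theorem B,
$$\varphi_x(u)\le c\,(1+|v_iQ(u)|)\,\mathbf 1_{\Lambda_x}(u)$$
for some constant $c$. So $\operatorname{Av}\varphi_x$ is tame.

The truncations $\min(\varphi_x,m)$ are positive combinations of indicators of lattices. They increase to $\varphi_x$, and their Fourier transforms increase to $\hat\varphi_x$. By dominated and monotone convergence, (7.1) holds for $\varphi_x$.

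With the notation of Proposition 5.1, put $f=\delta+\sum_{x\bmod\Pi}\varphi_x$. Then $\operatorname{Av}f=\operatorname{vol}(\mathbb T/\Pi)\,I$ on $A_V$. Also $f+\hat f=\sum_{x\bmod\Pi}h_x$. So (7.1) gives
$$(I-\mathcal HI)(Q(u))=\sum_{x\in\mathcal N^g(O_C)}h_x(u).$$

Sum over the triples $(i,\beta,T)$. There are $e_if_i$ choices of $\beta$, and $\sum_T\mathbf 1_T=\Theta\circ Q$. The map $Q$ pushes the measure on $V_i^\natural$ forward to $(1+q_i^{-1})\,d\zeta$ on its image. The result is $\mathcal K(Q(u))$. ∎

### 7.2. The analytic side

**Proposition 7.3.** *The functions $J_0$ and $\partial J$ are tame, and $\mathcal HJ_0=J_0$. If $J_0=\Theta$, then $\partial J-\mathcal H\partial J=\mathcal K$ almost everywhere on $A^-$.*

*Proof.* The lattices in $J_s$ come from $O_F$-lattices $\Lambda\subset A$ with $\Lambda\otimes O_E$ stable under $g$. The other conditions are $1\in\Lambda$ and $\xi\in\Lambda^*$, the dual for $\ell$. The $g$-stable lattices form finitely many $A^\times$-orbits. So $J_s$ is a finite sum of terms
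$$c\,q^{ms}\int_{A^\times}\mathbf 1_\Lambda(a^{-1})\,\mathbf 1_{\Lambda^*}(a\xi)\,\eta(a)|a|^s\,d^\times a .$$
This shows tameness. For $s$ near $0$, the Fourier transform of such a term is a constant times
$$q^{ms}\int_A\mathbf 1_\Lambda(y)\,\mathbf 1_\Lambda(by)\,\eta(y)|y|^{-s}\,dy.\tag{7.3}$$
Substituting $y\mapsto y/b$ gives
$$\tilde J_s(b)=\eta(b)\,|b|^{s-1}\,\tilde J_s(-1/b).$$
At $s=0$ this says $\mathcal HJ_0=J_0$. Differentiating, we find that $\partial J-\mathcal H\partial J$ has Fourier transform $\sum_if_iv_i(b)\tilde J_0(b)$.

Now write
$$v_i(b)=\sum_{m\ge1}\mathbf 1_{v_i(b)\ge m}+\sum_{m\le0}\big(\mathbf 1_{v_i(b)\ge m}-1\big).$$
By (7.3), $\tilde J_0(b)=O(\prod_j\min(1,|b_j|_j^{-1}))$. So this series multiplied by $\tilde J_0$ converges in $L^2$.

Multiplication by $\mathbf 1_{v_i(b)\ge m}$ corresponds to averaging over $|\zeta-\xi_i|_i\le q_i^m$. Suppose $J_0=\Theta$. The terms $-1$ contribute nothing on $A^-$, where $\Theta$ vanishes. There the inverse transform of $v_i\tilde J_0$ is
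$$\sum_{m\in\mathbb Z}q_i^{-m}\int_{|\zeta-\xi_i|_i\le q_i^m}\Theta(\xi^i,\zeta)\,d\zeta=\frac1{1-q_i^{-1}}\int_{A_i}\frac{\Theta(\xi^i,\zeta)}{|\xi_i-\zeta|_i}\,d\zeta .$$
Multiplying by $f_i$ and summing over $i$ gives $\mathcal K$. ∎

### 7.3. Proof of Theorem 6.1

We use induction on $n$. For $n=0$ the space is split and $J_0=\Theta=1$.

Let $n\ge1$, and suppose first that $g$ has distinct eigenvalues. The function $J_0-\Theta$ is $\mathcal H$-invariant, by (7.2) and Proposition 7.3. By Lemma 6.2 it is supported on $\{\ell(\xi)\in\pi O_F\}$. Lemma 7.1 and local constancy give $J_0=\Theta$.

Next put $\Phi=I-\mathbf 1_{A^-}\partial J$. Since $\mathcal H$ commutes with $\mathbf 1_{A^-}$, Propositions 7.2 and 7.3 give $\mathcal H\Phi=\Phi$. Lemmas 6.2 and 7.1 show that $\Phi=0$ almost everywhere. By local constancy, $\Phi=0$ on all of $A^\times$.

Finally, elements with distinct eigenvalues are dense in $U(V)$. For fixed $u$, the functions $J_s$, $\Theta$ and $\operatorname{Int}$ are locally constant in $g$, the last by Lemma 5.2. So both identities hold for all regular pairs. This proves Theorem 6.1, and with it Theorem A. ∎
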